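\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\e}{\varepsilon}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\kc}{\kappa_{\mathrm{c}}}
\newcommand{\dm}{\mathfrak{d}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\br}[1]{[\![\,#1\,]\!]}

\title[The singular parabolic Anderson model]{Critical Coupling and Dimension of the Singular Parabolic Anderson Model}
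\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the heat equation in dimension $d\geq3$ with a multiplicative Gaussian noise that is white in time and has spatial covariance $\kappa^2|x|^{-2}$. Mueller and Tribe solved this scale-invariant equation for $\kappa<(d-2)/2$ by means of second moments. We prove that it is well posed if and only if $\kappa\leq\kc$, the critical value included, that $\kc>(d-2)/2$ for $d\geq11$, and that $\kc\sim d/\sqrt2$ as $d\to\infty$. For every $0<\kappa\leq\kc$, the solution is an exact-dimensional measure whose dimension is deterministic and smaller than $d$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main results}
This paper establishes a sharp phase transition for the singular parabolic Anderson model
\begin{align}\label{e.pam}
\partial_t u=\tfrac12\Delta u+\kappa\,u\,\dot F,
\qquad
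\E\,\dot F(t,x)\dot F(t',x')=\frac{\delta(t-t')}{|x-x'|^{2}},
\qquad x\in\R^d,\ d\geq3 .
\end{align}
The equation is critical: diffusive scaling leaves the coupling constant $\kappa>0$ unchanged. Mueller and Tribe \cite{MT} constructed solutions for $\kappa<(d-2)/2$. They showed that these are singular measures and bounded their dimension from below. Their work leaves two basic questions open. For which $\kappa$ does a solution exist? Does the solution have a definite dimension, and is it smaller than $d$?

By a solution we mean an adapted process of positive measures that satisfies \eqref{e.pam} weakly and conserves mass in expectation; see Definition~\ref{d.sol}. The initial condition $u_0$ is any probability density. Fix a smooth compactly supported probability density $\rho$, and let $u^{[\e]}$ solve \eqref{e.pam} with $\dot F$ convolved in space with $\e^{-d}\rho(\cdot/\e)$.

\begin{thm}\label{t.main}
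There exists $\kc=\kc(d)\in(0,\infty)$, independent of $u_0$ and $\rho$, with the following properties.
\begin{enumerate}
\item If $\kappa\leq\kc$, then \eqref{e.pam} has a unique solution $u$, and $u^{[\e]}_t(\varphi)\to u_t(\varphi)$ in $L^1(\P)$ as $\e\to0$, for every $t>0$ and bounded measurable $\varphi$.
\item If $\kappa>\kc$, then \eqref{e.pam} has no solution, and $u^{[\e]}_t(1)\to0$ in probability for every $t>0$.
\end{enumerate}
\end{thm}

Thus the critical equation is solvable without further renormalization, unlike critical Gaussian multiplicative chaos with a logarithmic kernel. The next result locates the threshold.

\begin{thm}\label{t.value}
For every $d\geq3$,
\begin{align}\label{e.value}
\max_{1+2/d<p\leq2}\ \frac{1}{\sqrt{2p}}\Big(d-\frac{2}{p-1}\Big)\ \leq\ \kc\ \leq\ \frac{d}{\sqrt2}.
\end{align}
In particular, $\kc\geq(d-2)/2$, the inequality is strict for $d\geq11$, and $\kc=d/\sqrt2-O(\sqrt d)$.
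\end{thm}

Let $\ball(x,\varrho)$ be the ball of center $x$ and radius $\varrho$.

\begin{thm}\label{t.dim}
For $0<\kappa\leq\kc$ there exists a deterministic $\dm=\dm(d,\kappa)$ such that, for every $t>0$, almost surely,
\begin{align}\label{e.dim}
\lim_{\varrho\to0}\frac{\log u_t(\ball(x,\varrho))}{\log\varrho}=\dm
\qquad\text{for $u_t$-almost every }x .
\end{align}
Moreover, $\dm\leq\frac12\big(d+\sqrt{d^2-2\kappa^2}\big)<d$. For every $p\in(1,2]$ with $\sqrt{2p}\,\kappa<d-\frac{2}{p-1}$,
\begin{align}\label{e.dimlow}
\dm\geq\frac12\Big(d+\frac{2}{p-1}+\sqrt{\Big(d-\frac{2}{p-1}\Big)^2-2p\kappa^2}\ \Big).
\end{align}
Consequently, if $d\to\infty$ and $\kappa/d\to k<1/\sqrt2$, then $\dm/d\to\frac12(1+\sqrt{1-2k^2})$.
\end{thm}

The case $p=2$ of \eqref{e.dimlow} is the bound of \cite{MT}. We identify $d-\dm$ as twice an entropy rate in Section~\ref{s.compare}. For a fixed $d$ we have no closed formula for $\kc$ or $\dm$, and we do not decide whether $\kc=(d-2)/2$ when $3\leq d\leq10$.

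\subsection{Challenge caused by the lack of moments}
The second moment of $u$ is governed by the operator $\Delta+\kappa^2|x|^{-2}$. By Hardy's inequality, this operator is bounded above exactly when $\kappa\leq(d-2)/2$. Past that value the chaos expansion of \cite{MT} diverges in $L^2$. At $\kc$, we have no a priori bound on any moment of order larger than one.

Our approach to the dimension draws on the work of Gu and Tsai \cite{GT} on the two-dimensional Stochastic Heat Flow (SHF), where moments also fail to describe typical behavior. They cut time at geometrically spaced points and compare the averaged flow with a product of independent partition functions, each started from a heat kernel. Since the difference of the two is dominated by rare events, they control the \emph{ratio}. They also bound the energy of the \emph{normalized} endpoint measure by testing it against Gaussians of all widths.

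We use such a ratio in Section~\ref{s.geom}, and our energy bound in Proposition~\ref{p.hardy} resembles theirs. The estimates of \cite{GT}, however, rest on second moments and on the disorder being weak in all but a few time intervals. Here every interval carries disorder of the same strength. We control the ratio by a first moment under the size-biased law, and we control the normalized energy by exact identities that hold for every measure.

\subsection{Toward directed polymers}
Consider the Brownian polymer in a Gaussian environment that is white in time and has the smooth spatial covariance $\kappa^2(1-e^{-|x|^2})/|x|^2$. Let $\mathsf{Z}_t$ be its mean-one partition function, with the starting point uniform in the unit cube. Covariance decay of order $|x|^{-2}$ is the borderline between the two regimes found by Lacoin \cite{Lac}. Our threshold is also the threshold for exponential decay in this model.

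\begin{cor}\label{c.polymer}
If $\kappa\leq\kc$, then $t^{-1}\E\log\mathsf{Z}_t\to0$ as $t\to\infty$. If $\kappa>\kc$, then $\limsup_{t\to\infty}t^{-1}\E\log\mathsf{Z}_t<0$.
\end{cor}

\subsection{Some related literature}
The closest earlier work is \cite{MT}. To our knowledge, \eqref{e.pam} had not been solved for any $\kappa>(d-2)/2$. For the borderline polymer in three dimensions, Cao, Rang and Wu \cite{CRW} proved that strong disorder holds at every temperature, while the free energy vanishes at high temperature. In two dimensions, critical models require a vanishing coupling constant; see \cite{CSZ} for the SHF and \cite{BC,CD} for long-range correlations. For independent disorder in $d\geq3$, Junk and Lacoin \cite{JL} proved that weak disorder holds at the critical temperature. Theorem~\ref{t.main} has a similar form, although its proof is much shorter because of scale invariance.

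Several of our arguments adapt known ones. The zero-one law in Lemma~\ref{l.01} follows Kahane \cite{Kah}, and we describe the size-biased law as a random shift, as in Shamov \cite{Sha}. The finite-volume criterion in Proposition~\ref{p.open} is of the type used in \cite{CV,BCT}. Section~\ref{s.geom} follows the proofs of the Shannon--McMillan--Breiman theorem in \cite{Bar,AC}.

Proposition~\ref{p.hardy} can be read as a Hardy inequality for a fractional number $p\leq2$ of particles. For an integer number $n$, the inequality of \cite{HHLT} corresponds to the coupling $(d-2)/\sqrt{2n}$, so the value $d/\sqrt2$ is what the formal limit $n\to1$ suggests. The large-$d$ limit of such models was studied with replicas by M\'ezard and Parisi \cite{MP}. Our integrations by parts are in the spirit of the overlap identities of spin glass theory \cite{GG}.

\subsection{Outline of proof}
We regularize the noise so that the approximations form a martingale. The limit either retains its full mean or vanishes, and $\kc$ separates the two cases.

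The first step proves \eqref{e.value}. We follow the $p$th powers of the Gaussian averages of $u$, at all scales together. Their drift has two terms: the heat flow, and the $|x|^{-2}$-energy of $u$ after Gaussian localization and normalization. For $p>1$ we bound this energy from above and obtain a supermartingale. For $p<1$ we bound it from below and obtain decay.

The second step is the decoupling. Along equally spaced times, it shows that vanishing is an open condition in $\kappa$, so $\kc$ belongs to the solvable range. Along the times $\tau^{-i}$, we consider the ratio
\begin{align}\label{e.ratio}
\frac{\prod_{i=1}^nL_{\tau^{-i},\tau^{1-i}}}{L_{\tau^{-n},1}},
\end{align}
where $L_{s,t}$ is the partition function over $[s,t]$ started from the heat kernel of variance $s$. Under the size-biased law, this ratio has mean at most one. This forces an $L\log L$ bound even at $\kc$, and then an almost sure growth rate for $L_{t,1}$ as $t\to0$.

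The third step restores the initial interval $[0,t]$ and turns the growth rate into \eqref{e.dim}.

\subsection*{Outline of paper}
Section~\ref{s.prelim} contains the definitions and the dichotomy. Sections~\ref{s.overlap}, \ref{s.decoupling} and \ref{s.compare} carry out the three steps. Appendix~\ref{s.a.sol} relates the martingale limit to solutions and mollifiers, and Appendix~\ref{s.a.polymer} proves Corollary~\ref{c.polymer}.

\section{Formulation, tools, dichotomy}\label{s.prelim}

\subsection{Formulation}
Let $\xi$ be a white noise in $(s,a,y)\in\R\times(0,\infty)\times\R^d$, with law $\P$. Put $k_a(x):=(4a/\pi)^{d/4}e^{-2a|x|^2}$. Since $k_a*k_a(x)=e^{-a|x|^2}$ and $\int_0^\infty e^{-a|x|^2}\d a=|x|^{-2}$, we may realize the noise in \eqref{e.pam} as
\[
\dot F(s,x)=\int k_a(x-y)\,\xi(s,a,y)\,\d a\,\d y .
\]
Let $\F_I$ be generated by $\xi$ on $\{s\in I\}$, and let $\G_\e$ be generated by $\xi$ on $\{a\leq\e^{-2}\}$.

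\begin{defn}\label{d.sol}
A solution of \eqref{e.pam} is an $(\F_{[0,t]})$-progressively measurable process $u_t$ of finite positive measures with the following properties. For every $t$, we have $\E u_t(1)=1$ and $\int_0^t\d s\iint u_s(\d x)u_s(\d x')|x-x'|^{-2}<\infty$ a.s. For every $t$ and $\psi\in C^{1,2}_{\mathrm b}$, almost surely,
\begin{align}\label{e.weak}
u_t(\psi_t)=u_0(\psi_0)+\int_0^t u_s\big(\partial_s\psi_s+\tfrac12\Delta\psi_s\big)\d s
+\kappa\int_{0\leq s\leq t}\big(k_a*(\psi_su_s)\big)(y)\,\xi(\d s\,\d a\,\d y).
\end{align}
Uniqueness is understood up to modification.
\end{defn}

Keeping only $a\leq\e^{-2}$ gives a noise with the covariance $R_\e(x):=(1-e^{-|x|^2/\e^2})/|x|^2$, which satisfies
\begin{align}\label{e.R}
(\e^2+|x|^2)^{-1}\leq R_\e(x)\leq\min\{\e^{-2},|x|^{-2}\}.
\end{align}
Let $W=W_{s,t}$ be the measure of Brownian paths on $[s,t]$ whose starting point has Lebesgue measure. For a path $B$, put $k^B(s',a,y):=k_a(B_{s'}-y)$ for $s'$ in the domain of $B$, and $k^B:=0$ otherwise. For $G\in L^1(W)$, define
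\begin{align*}
M^\e_{s,t}[G]&:=\int W(\d B)\,G(B)\exp\Big(\kappa\,\xi\big(k^B1_{a\leq\e^{-2}}\big)-\tfrac12\kappa^2\e^{-2}(t-s)\Big),\\
Z^\e_{s,t}(f,f')&:=M^\e_{s,t}\big[f(B_s)f'(B_t)\big],
\qquad u^\e_t(\varphi):=Z^\e_{0,t}(u_0,\varphi).
\end{align*}
By the Feynman--Kac formula, $u^\e$ satisfies \eqref{e.weak} with the stochastic integral restricted to $a\leq\e^{-2}$. As $\e$ decreases, $M^\e_{s,t}[G]$ is an $L^1$-bounded $(\G_\e)$-martingale with mean $W[G]$. We denote the almost sure limits by $M_{s,t}[G]$ and $Z_{s,t}(f,f')$.

\subsection{Notation and tools}
Write $g_r(x):=(2\pi r)^{-d/2}e^{-|x|^2/2r}$, $P_r\nu:=g_r*\nu$, $K:=[0,1)^d$ and $K_j:=j+K$. The letter $c$ denotes a finite positive constant that may change from line to line. It may depend on $d$, $\kappa$ and fixed exponents. We indicate any other dependence.

The law of $\xi$ is invariant under space-time translations and time reversal. It is also invariant under $S_\lambda\xi(s,a,y):=\lambda^{d/2}\xi(\lambda^2s,\lambda^{-2}a,\lambda y)$. We have $S_\lambda k^B=k^{B'}$ for $B'_s=B_{\lambda^2s}/\lambda$, and therefore
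\begin{align}\label{e.scaling}
Z^\e_{s,t}(f,f')\circ S_\lambda=Z^{\lambda\e}_{\lambda^2s,\lambda^2t}\big(\lambda^{-d}f(\cdot/\lambda),f'(\cdot/\lambda)\big).
\end{align}
Conditioning $M^\e_{s,t}[G]$ on $\F_I$ switches off the noise at times outside $I$.

For $r<r'$ we have $|y-z|^2/r'\leq|y-x|^2/r+|x-z|^2/(r'-r)$. Hence every positive measure $\nu$ satisfies the Harnack inequality
\begin{align}\label{e.harnack}
P_{r'}\nu(z)\geq(r/r')^{d/2}\,e^{-|z-x|^2/2(r'-r)}\,P_r\nu(x).
\end{align}
If $P_1\nu(x)<\infty$ and $\eta>0$, then as $r\to0$,
\[
c^{-1}r^{-d/2}\nu(\ball(x,r^{1/2}))\leq P_r\nu(x)\leq r^{-d/2}\nu(\ball(x,r^{1/2-\eta}))+O(e^{-r^{-\eta}}).
\]
Consequently, for $\delta\in[0,d]$,
\begin{align}\label{e.equiv}
\nu(\ball(x,\varrho))=\varrho^{\delta+o(1)}\quad\Longleftrightarrow\quad P_r\nu(x)=r^{(\delta-d)/2+o(1)}.
\end{align}

\subsection{Dichotomy}
\begin{lem}\label{l.01}
For each $\kappa$, one of the following holds for all $s<t$ and all $G\in L^1(W_{s,t})$. Either $M^\e_{s,t}[G]\to M_{s,t}[G]$ in $L^1(\P)$, and we call $\kappa$ \emph{regular}; or $M_{s,t}[G]=0$ a.s., and we call $\kappa$ \emph{degenerate}. If $\kappa$ is regular, so is every smaller value.
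\end{lem}
\begin{proof}
Fix $s<t$. By Fatou's lemma, $G\mapsto\E M[G]$ is a positive linear functional dominated by $W$. Hence $\E M[G]=W[\vartheta G]$ for some function $0\leq\vartheta\leq1$ of the path.

Let $\gamma\in H^1([s,t];\R^d)$ be deterministic. The sheared noise $\xi(s',a,y+\gamma_{s'})$ has law $\P$. Substituting it in $M[G]$ gives $M[J\,G(\cdot-\gamma)]$, where $J$ is the density of the law of $B+\gamma$ with respect to $W$. Taking expectations, we get $W[\vartheta G]=W[\vartheta(\cdot+\gamma)G]$, so $\vartheta(\cdot+\gamma)=\vartheta$ a.e. Constant $\gamma$ show that $\vartheta$ does not depend on the starting point. A function on Wiener space that is a.e.\ invariant under each Cameron--Martin shift is a.e.\ constant \cite[Section~2.5]{Bog}. Thus $\vartheta$ is a constant. By translation and scaling, it does not depend on $s,t$.

Now condition on $\G_\e$ and apply the same argument to the noise on $\{a>\e^{-2}\}$. This gives $\E[M[G]\,|\,\G_\e]=\vartheta_\e M^\e[G]$ for a constant $\vartheta_\e$. Taking expectations shows that $\vartheta_\e=\vartheta$. Sending $\e\to0$ gives $M[G]=\vartheta M[G]$, so $\vartheta\in\{0,1\}$. When $\vartheta=1$, Scheff\'e's lemma yields convergence in $L^1$.

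For $\kappa'<\kappa$, write $\kappa\xi$ in law as $\kappa'\xi+(\kappa^2-\kappa'^2)^{1/2}\xi'$ with an independent copy $\xi'$. This exhibits $M^\e[G]$ at coupling $\kappa'$ as a conditional expectation of $M^\e[G]$ at coupling $\kappa$. Uniform integrability therefore passes from $\kappa$ to $\kappa'$.
\end{proof}

We define $\kc:=\sup\{\kappa:\kappa\text{ is regular}\}$.

Let $\kappa$ be regular. The measures $Z^\e_{s,t}$ converge vaguely to a random measure whose mean is the heat kernel. By approximation in $L^1$, its integral against $f\otimes f'$ is $Z_{s,t}(f,f')$ a.s., whenever $f\in L^1$ and $f'$ is bounded, or conversely. We put $u_t:=Z_{0,t}(u_0,\cdot)$. For a probability density $f$,
\begin{align}\label{e.plant}
\P(\d\xi)\,Z_{s,t}(\d x,1)f(x)\ \text{ is the law of }\ (\xi+\kappa k^B,\,B_s),
\end{align}
where $B$ is a Brownian motion on $[s,t]$, independent of $\xi$, and $B_s$ has density $f$. On $\G_\e$ this is the Cameron--Martin theorem, because $\E[Z_{s,t}|\G_\e]=Z^\e_{s,t}$. The general case follows by the monotone class theorem.

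\section{Bounding the overlap}\label{s.overlap}

Let $\nu$ be a nonzero finite positive measure. For $r>0$ and $z\in\R^d$, put
\[
m=m(r,z):=P_r\nu(z),\qquad N_p(\nu,r):=\int m(r,z)^p\,\d z .
\]
Let $\av{\cdot}$ be the expectation over independent $x_1,x_2$ with law $g_r(x-z)\nu(\d x)/m$. Define
\[
\zeta_i:=\frac{x_i-z}{\sqrt r},\quad v:=\av{\zeta_1},\quad T:=\av{|\zeta_1-v|^2},\quad
\sigma:=\zeta_1+\zeta_2,\quad Y:=|\zeta_1-\zeta_2|^2 .
\]
Note that $\av{Y}=2T$. The operators $\sqrt r\,\nabla_z$ and $2r\partial_r$ multiply $g_r(x_i-z)$ by $\zeta_i$ and by $|\zeta_i|^2-d$, respectively. Hence
\begin{align}\label{e.deriv}
\sqrt r\,\nabla_z m=mv,\qquad \sqrt r\,\operatorname{div}_zv=T-d,\qquad 2r\,\partial_rm=m\,(|v|^2+T-d).
\end{align}
For $p>0$ and $n\geq0$, we also have
\begin{align}\label{e.dom}
m(r,z)^p\av{|\zeta_1|^n}\leq c(p,n)\,m(2r,z)^p .
\end{align}
For $p\geq1$, this follows from $|\zeta_1|^ng_r(x_1-z)\leq c\,g_{2r}(x_1-z)$ and $m(r,z)\leq c\,m(2r,z)$. For $p<1$, use in addition $\av{|\zeta_1|^n}\leq\av{|\zeta_1|^{n/p}}^p$.

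In the next two propositions we fix
\begin{align}\label{e.pb}
1<p\leq2,\qquad D:=\tfrac d2(p-1),\qquad 1<b<D,
\end{align}
and write
\[
\Phi(\nu):=\int_0^\infty r^{b-1}N_p(\nu,r)\,\d r,\qquad \Psi(\nu):=\int_0^\infty r^{b-2}N_p(\nu,r)\,\d r .
\]

\begin{prop}\label{p.hardy}
If $\Psi(\nu)<\infty$, then
\begin{align}\label{e.hardy}
\int_0^\infty r^{b-1}\,\d r\int m^p\,\big\langle|x_1-x_2|^{-2}\big\rangle\,\d z\leq\frac{p-1}{4(D-b)}\,\Psi(\nu).
\end{align}
\end{prop}
\begin{proof}
For $\lambda\geq0$, put $A:=e^{-\lambda Y}$ and
\[
\br{X}:=\frac1{\Psi(\nu)}\int_0^\infty r^{b-2}\,\d r\int m^p\av{AX}\,\d z,\qquad \phi(\lambda):=\br{1}.
\]
Then $\phi(0)=1$ and $\phi'=-\br{Y}$. We derive a differential inequality for $\phi$.

Observe that
\[
m^p\av{AX}=m^{p-2}\iint g_r(x_1-z)g_r(x_2-z)\,AX\,\nu(\d x_1)\nu(\d x_2).
\]
For fixed $x_1,x_2$, the factor $A$ does not depend on $z$, and $r\partial_rA=\lambda YA$. The $z$-divergences of $m^p\av{A\sigma}$ and $m^p\av{A}v$ integrate to zero, and so does the $r$-derivative of $r^{b-1}m^p\av{A}$. There are no boundary terms, because \eqref{e.dom} makes these expressions and their derivatives integrable, with respect to $\d z$ in the first two cases and in the variables $(\log r,z)$ in the third. Using \eqref{e.deriv} and $|\zeta_1|^2+|\zeta_2|^2=(Y+|\sigma|^2)/2$, we obtain, in this order,
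\begin{align}
\br{|\sigma|^2-(2-p)\,\sigma\cdot v-2d}&=0,\label{e.id1}\\
\br{\sigma\cdot v-(2-p)|v|^2+T-d}&=0,\label{e.id2}\\
\br{\tfrac12(Y+|\sigma|^2)-(2-p)(|v|^2+T)-pd+2(b-1)+2\lambda Y}&=0.\label{e.id3}
\end{align}
Put $E:=2|v|^2+2T-\sigma\cdot v$. Subtracting \eqref{e.id1} from twice \eqref{e.id3} gives
\begin{align}\label{e.id4}
(1+4\lambda)\br{Y}=4(D-b+1)\,\phi+(2-p)\br{E}.
\end{align}
Subtracting twice \eqref{e.id2} from \eqref{e.id1} gives
\[
\br{|\sigma|^2}=\br{(4-p)\,\sigma\cdot v-2(2-p)|v|^2+2T},
\]
which rearranges into
\begin{align}\label{e.id5}
p\,\br{E}=\br{|\sigma-2v|^2}+(p-1)\br{2T}.
\end{align}

We now use two properties of $A$. First, $A$ is a positive definite kernel in $(\zeta_1,\zeta_2)$. Since $|\sigma-2v|^2=Y+4(\zeta_1-v)\cdot(\zeta_2-v)$, it follows that $\av{A|\sigma-2v|^2}\geq\av{AY}$. Second, $A$ is a nonincreasing function of $Y$, so $\av{AY}\leq\av{A}\av{Y}=2T\av{A}$. Inserting both in \eqref{e.id5} yields $\br{E}\geq\br{Y}$. As $p\leq2$, \eqref{e.id4} now gives
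\[
-(p-1+4\lambda)\,\phi'\geq4(D-b+1)\,\phi,
\qquad\text{so}\qquad
\phi(\lambda)\leq\Big(1+\frac{4\lambda}{p-1}\Big)^{-(D-b+1)} .
\]
Integrate over $\lambda\in(0,\infty)$ and use $\int_0^\infty A\,\d\lambda=r|x_1-x_2|^{-2}$ to conclude \eqref{e.hardy}.
\end{proof}

For the rest of this section, take $u_0=g_1$ and $\nu=u^\e_t$. By \eqref{e.weak}, $m$ is a positive continuous semimartingale in $t$. Its drift is $\frac12\Delta m=\partial_rm$, and its quadratic variation has the rate $\kappa^2m^2\av{R_\e(x_1-x_2)}$. For any $p>0$, It\^o's formula shows that
\begin{align}\label{e.ito}
m^p\ \text{ has the drift }\ \partial_r(m^p)+\tfrac12p(p-1)\kappa^2\,m^p\av{R_\e(x_1-x_2)} .
\end{align}
Minkowski's inequality gives $\|m\|_{L^q(\P)}\leq c(q,\e,t)\,g_{1+t+r}(z)$ for all $q$. Together with \eqref{e.R} and \eqref{e.dom}, this shows that the local martingales below are martingales, and it justifies Fubini's theorem. It also gives $\E N_p(u^\e_t,r)\leq c(\e,t)(1+r)^{-D}$, so $\Phi(u^\e_t)$ and $\Psi(u^\e_t)$ are integrable under \eqref{e.pb}.

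\begin{prop}\label{p.large}
Assume \eqref{e.pb} and put
\[
\mu:=b-1-\frac{p(p-1)^2\kappa^2}{8(D-b)} .
\]
If $\mu\geq0$, then $\kappa$ is regular. If $\mu>0$, then $\Psi(u_t)<\infty$ a.s., for almost every $t$.
\end{prop}
\begin{proof}
Integrate \eqref{e.ito} against $r^{b-1}\d r\,\d z$. The first term gives $-(b-1)\Psi$. Bound the second with \eqref{e.R} and \eqref{e.hardy}. We obtain
\[
\E\,\Phi(u^\e_t)+\mu\int_0^t\E\,\Psi(u^\e_s)\,\d s\leq\Phi(g_1)<\infty .
\]
Since $\nu(K)^p\leq c\,\Phi(\nu)$, the martingale $u^\e_1(K)$ is bounded in $L^p$ when $\mu\geq0$. Its limit has a positive mean, so $\kappa$ is regular. The second claim follows from Fatou's lemma.
\end{proof}

\begin{prop}\label{p.small}
Let $\kappa$ be regular, $0<p<1$, and $w,r_0\in(0,1]$. With $r(t):=r_0+(1-w^2)(1-t)$,
\begin{align}\label{e.small}
\E\,N_p(u_1,r_0)\leq c\,\exp\Big(-\frac{1-p}{2}\big(\sqrt{2p}\,\kappa w-dw^2\big)\int_0^1\frac{\d t}{r(t)}\Big).
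\end{align}
\end{prop}
\begin{proof}
The divergence of $m^pv$ integrates to zero, so $\int m^p(p|v|^2+T-d)\,\d z=0$. By \eqref{e.deriv},
\[
\int\partial_r(m^p)\,\d z=\frac{p}{2r}\int m^p(|v|^2+T-d)\,\d z=\frac{1-p}{2r}\int m^p(d-T)\,\d z .
\]
By \eqref{e.R} and Jensen's inequality, $\av{R_\e(x_1-x_2)}\geq1/(2rT')$, where $T':=T+\e^2/2r$.

Let $n(t):=\E N_p(u^\e_t,r(t))$. Letting $r$ move with $t$ multiplies the first term of \eqref{e.ito} by $1+r'(t)=w^2$. Hence, with $r=r(t)$,
\begin{align*}
n'(t)&\leq\frac{1-p}{2r}\,\E\int m^p\Big(w^2d+\frac{\e^2}{2r_0}-w^2T'-\frac{p\kappa^2}{2T'}\Big)\d z\\
&\leq\frac{1-p}{2r}\Big(w^2d+\frac{\e^2}{2r_0}-\sqrt{2p}\,\kappa w\Big)n(t).
\end{align*}
The last step is the arithmetic-geometric mean inequality. Now use $n(0)\leq c$, Gr\"onwall's inequality, and Fatou's lemma as $\e\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.value}]
For $1+2/d<p\leq2$, choose $b=(D+1)/2$ in Proposition~\ref{p.large}. The condition $\mu\geq0$ becomes
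\[
\kappa^2\leq\frac{2(D-1)^2}{p(p-1)^2}=\frac1{2p}\Big(d-\frac2{p-1}\Big)^2,
\]
which proves the lower bound. At $p=2$ the right side equals $(d-2)^2/4$. Its logarithmic derivative there is $\frac4{d-2}-\frac12$, which is negative for $d\geq11$. The choice $p=1+d^{-1/2}$ gives $\kc\geq d/\sqrt2-O(\sqrt d)$.

Suppose that some $\kappa>d/\sqrt2$ is regular. Choose $p<1$ with $\sqrt{2p}\,\kappa>d$. By concavity, $N_p(\nu,r)\geq\nu(1)^p\int g_r^p$. Thus \eqref{e.small} with $w=1$ gives
\[
\E\,u_1(1)^p\leq c\,r_0^{-d(1-p)/2}e^{-1/(cr_0)} .
\]
Sending $r_0\to0$ contradicts $\E u_1(1)=1$.
\end{proof}

\section{Decoupling}\label{s.decoupling}

\subsection{Equally spaced times}
Put $\bar g(y):=\sup_{x\in K}g_1(y-x)$ and
\[
\Xi(\kappa,\e):=\sum_{j\in\Z^d}\E\,Z^\e_{0,1}(\bar g,1_{K_j})^{1/2}.
\]
By Jensen's inequality, the $j$th term is at most $(\int_{K_j}P_1\bar g)^{1/2}$. This bound is summable and does not depend on $\kappa$ or $\e$.

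\begin{prop}\label{p.open}
For every probability density $f$ supported in $K$,
\begin{align}\label{e.fv}
\E\,Z^\e_{0,t}(f,1)^{1/2}\leq\Xi(\kappa,\e)^{\lfloor t/2\rfloor}.
\end{align}
Moreover, $\kappa$ is degenerate if and only if $\Xi(\kappa,\e)<1$ for some $\e\leq1$. In particular, $\kc$ is regular.
\end{prop}
\begin{proof}
Let $n=\lfloor t/2\rfloor$ and $I=\bigcup_{i=1}^n[2i-1,2i]$. Decompose the paths according to the cubes $K_{j_i}$ that contain $B_{2i}$, with $j_0=0$. After conditioning on $\F_I$, the path moves by the heat kernel during $[2i-2,2i-1]$. Hence
\[
\E\big[Z^\e_{0,t}(f,1)\,\big|\,\F_I\big]\leq\sum_{j_1,\dots,j_n}\ \prod_{i=1}^nZ^\e_{2i-1,2i}\big(\bar g(\cdot-j_{i-1}),1_{K_{j_i}}\big).
\]
The factors are independent. Jensen's inequality, the subadditivity of the square root, and translation invariance give \eqref{e.fv}.

Suppose that $\kappa$ is degenerate. Each $Z^\e_{0,1}(\bar g,1_{K_j})^{1/2}$ is bounded in $L^2$ and tends to zero, so $\Xi(\kappa,\e)\to0$ by dominated convergence. Conversely, suppose that $\Xi(\kappa,\e_0)<1$, and put $\lambda=\e_0/\e$. By \eqref{e.scaling}, $Z^\e_{0,1}(1_K,1)$ has the law of $\lambda^{-d}Z^{\e_0}_{0,\lambda^2}(1_{\lambda K},1)$. Covering $\lambda K$ by unit cubes, we get for $\lambda\geq1$
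\begin{align}\label{e.cover}
\E\,Z^\e_{0,1}(1_K,1)^{1/2}\leq(\lambda+1)^d\,\Xi(\kappa,\e_0)^{\lfloor\lambda^2/2\rfloor}\longrightarrow0\qquad\text{as }\e\to0 .
\end{align}
Thus $\kappa$ is degenerate.

For fixed $\e$, the function $\Xi(\cdot,\e)$ is continuous. The degenerate values therefore form an open set. By Lemma~\ref{l.01} and Theorem~\ref{t.value}, this set is $(\kc,\infty)$.
\end{proof}

Theorem~\ref{t.main} follows from Proposition~\ref{p.open} and from Lemma~\ref{l.sol} in Appendix~\ref{s.a.sol}.

\subsection{Geometrically spaced times}\label{s.geom}
Here and in Section~\ref{s.compare}, $\kappa$ is regular. Let $B$ be a Brownian motion on $[0,\infty)$ started at the origin and independent of $\xi$. Let $\Q$ be the law of $\xi+\kappa k^B$. By \eqref{e.plant}, for $0<s<t$,
\[
L_{s,t}:=Z_{s,t}(g_s,1)=\frac{\d\Q}{\d\P}\Big|_{\F_{[s,t]}} .
\]
We set $L_{s,s}:=1$. Scaling acts on the Gaussian family $(\xi,B)$ by orthogonal maps that tend weakly to zero as $\lambda\to0$, so this action is mixing. It follows that $S_\lambda$ preserves $\Q$ and is ergodic for each $\lambda<1$. By \eqref{e.scaling}, $L_{s,t}\circ S_\lambda=L_{\lambda^2s,\lambda^2t}$. Define
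\[
H(\tau):=\E\big[L_{1,\tau}\log L_{1,\tau}\big]=\E_\Q\log L_{1,\tau}\in[0,\infty].
\]

\begin{lem}\label{l.entropy}
For every $\tau>1$, we have $H(\tau)\leq\frac d2\log\tau$.
\end{lem}
\begin{proof}
Under $\P$, the factors in the numerator of \eqref{e.ratio} are independent and have mean one. The denominator is the density of $\Q$. Hence the ratio has $\Q$-mean at most one. By the Borel--Cantelli lemma, it is eventually smaller than $n^2$, $\Q$-a.s.

Under $\Q$, the logarithms of the factors form a stationary ergodic sequence with mean $H(\tau)$ and integrable negative part. The ergodic theorem gives
\begin{align}\label{e.liminf}
\liminf_{n\to\infty}\tfrac1n\log L_{\tau^{-n},1}\geq H(\tau)\qquad\Q\text{-a.s.}
\end{align}

It now suffices to show that $t^{d/2}L_{t,1}$ is tight under $\Q$ for $t\in(0,\frac12]$. Let $V(\d x):=Z_{t,1}(\d x,1)$ and $X_t:=P_2V(0)$. Since $g_{2-t}\leq c\,g_2$,
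\[
X_t=\E\big[Z_{0,1}(g_{2-t},1)\,\big|\,\F_{[t,1]}\big]\leq c\,\E\big[Z_{0,1}(g_2,1)\,\big|\,\F_{[t,1]}\big].
\]
So $(X_t)$ is uniformly integrable. By \eqref{e.harnack}, $t^{d/2}P_tV(z)\leq cX_t$ for $z\in K$. Since $1_K\leq c\,g_1$, we also have $\int_KP_tV\leq cX_t$. Translation invariance of $\P$ gives
\[
\Q\big[t^{d/2}L_{t,1}>\ell\big]=\int_K\E\big[P_tV(z);\ t^{d/2}P_tV(z)>\ell\big]\d z\leq c\,\E\big[X_t;\ cX_t>\ell\big].
\]
This tends to zero as $\ell\to\infty$, uniformly in $t$.
\end{proof}

For integers $n\geq2$, put $\Lambda_n:=L_{1,n}/L_{2,n}$.

\begin{prop}\label{p.smb}
We have $\E_\Q\sup_n|\log\Lambda_n|<\infty$. The limit
\[
h:=\lim_{k\to\infty}\frac{H(2^k)}{k\log2}\in[0,d/2]
\]
exists, and $\log L_{2^{-n},1}=(h+o(1))\,n\log2$ holds $\Q$-a.s.
\end{prop}
\begin{proof}
Let $\Q'$ be the product of $\P$ on $\F_{[1,2]}$ and $\Q$ on $\F_{[2,\infty)}$. Since $L_{2,n}=\E[L_{1,n}|\F_{[2,n]}]$, the measure $\Q$ has the density $\Lambda_n$ with respect to $\Q'$ on $\F_{[1,n]}$. Thus $\Lambda_n$ is a $\Q'$-martingale, and the relative entropy $\E_\Q\log\Lambda_n$ is nondecreasing in $n$.

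For $n=2^k$, this entropy equals $H(2^k)-H(2^{k-1})$. These increments are nondecreasing, and Lemma~\ref{l.entropy} bounds their averages. They therefore converge to a limit $h\log2$ with $h\leq d/2$. Hence $\Lambda_n$ is bounded in $L\log L(\Q')$. It converges almost surely to the density $\Lambda_\infty$ of $\Q$ on $\F_{[1,\infty)}$, and $\E_\Q|\log\Lambda_\infty|<\infty$.

For $\ell>1$, Doob's inequality gives
\[
\Q\big[\sup_n\Lambda_n>\ell^2\big]\leq\Q[\Lambda_\infty>\ell]+\ell\,\Q'\big[\sup_n\Lambda_n>\ell^2\big]\leq\Q[\Lambda_\infty>\ell]+\ell^{-1}.
\]
Also, $1/\Lambda_n$ is a $\Q$-supermartingale, so $\Q[\inf_n\Lambda_n<1/\ell]\leq1/\ell$. These two bounds prove the first claim. They also give $\E_\Q\log\Lambda_\infty=h\log2$, by dominated convergence.

Finally, with $S:=S_{1/\sqrt2}$, scaling gives
\[
\log L_{2^{-n},1}=\sum_{k=1}^n\log\frac{L_{2^{-k},1}}{L_{2^{1-k},1}}=\sum_{k=1}^n(\log\Lambda_{2^k})\circ S^k .
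\]
Breiman's form of the ergodic theorem \cite{Bre} states that if $S$ is ergodic, $X_k\to X$ a.s., and $\sup_k|X_k|$ is integrable, then $\frac1n\sum_{k\leq n}X_k\circ S^k$ converges a.s.\ to the mean of $X$. Applying it to $X_k=\log\Lambda_{2^k}$ completes the proof.
\end{proof}

\section{Comparison for the first interval}\label{s.compare}

We prove Theorem~\ref{t.dim} with $\dm:=d-2h$. Put
\[
U(\d x):=Z_{0,1}(\d x,1),\qquad t_n:=2^{-n},\qquad V_n(\d x):=Z_{t_n,1}(\d x,1).
\]
Since $\E P_2U(0)=1$, \eqref{e.harnack} shows that almost surely $P_1U(x)<\infty$ for all $x$. Proposition~\ref{p.smb} describes $V_n$ near a typical point. We transfer this information to $U$, which also feels the noise during $[0,t_n]$.

\begin{lem}\label{l.local}
Almost surely, $P_rU(x)=r^{-h+o(1)}$ as $r\to0$, for $U$-almost every $x$.
\end{lem}
\begin{proof}
By translation invariance, it suffices to work under the probability measure $\hat\P(\d\xi,\d x):=\P(\d\xi)U(\d x)1_K(x)$. Enlarge the space by independent standard Gaussian vectors $G_n$, and let $z_n:=x+\sqrt{t_n}\,G_n$. Almost surely, $|z_n-x|^2/t_n=O(\log n)$.

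By \eqref{e.plant}, the noise on $[0,1]$ seen from $x$ has the law $\Q$. The noise seen from $z_n$ has the law $Z_{0,1}(g_{t_n},1)\,\d\P$. The pairs $(\xi|_{[t_n,1]},x)$ and $(\xi,z_n)$ have laws that are absolutely continuous with respect to the product of $\P$ and Lebesgue measure. We may therefore evaluate averages of $V_n$ around $x$, and of $U$ and $V_n$ around $z_n$, by shifting the noise. In particular, Proposition~\ref{p.smb} gives
\begin{align}\label{e.c1}
P_{t_n}V_n(x)=t_n^{-h+o(1)}\qquad\hat\P\text{-a.s.}
\end{align}

We first change the center and the width. The ratio $P_{4t_n}V_n(x)/P_{t_n}V_n(x)$ has the law of $Z_{t_n,1}(g_{4t_n},1)/L_{t_n,1}$ under $\Q$. Its mean is at most one, so it is eventually smaller than $n^2$. Together with \eqref{e.harnack}, this gives
\begin{align}\label{e.c2}
n^{-O(1)}P_{t_n}V_n(x)\leq P_{2t_n}V_n(z_n)\leq n^{O(1)}P_{4t_n}V_n(x)\leq n^{O(1)}P_{t_n}V_n(x).
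\end{align}

Next we restore the first interval. The ratio $P_{t_n}U(z_n)/P_{2t_n}V_n(z_n)$ has the law of
\[
\frac{Z_{0,1}(g_{t_n},1)}{Z_{t_n,1}(g_{2t_n},1)}\qquad\text{under}\qquad Z_{0,1}(g_{t_n},1)\,\d\P .
\]
Shift time by $t_n$ and then rescale it by $1/t_n$. This shows that the same law is that of $\Lambda_{1+2^n}$ under $\Q$. For $\eta>0$, Proposition~\ref{p.smb} gives
\[
\sum_n\Q\big[|\log\Lambda_{1+2^n}|>\eta n\big]\leq\sum_n\Q\big[\sup_k|\log\Lambda_k|>\eta n\big]<\infty .
\]
So the ratio is $e^{o(n)}$ almost surely. Combining this with \eqref{e.c1} and \eqref{e.c2} yields $P_{t_n}U(z_n)=t_n^{-h+o(1)}$.

Finally, for $t_{n+1}\leq r\leq t_n$, \eqref{e.harnack} gives
\[
n^{-O(1)}P_{t_{n+2}}U(z_{n+2})\leq P_rU(x)\leq n^{O(1)}P_{t_{n-1}}U(z_{n-1}),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.dim}]
By Lemma~\ref{l.local} and \eqref{e.equiv}, $U$ has local dimension $\dm$ at $U$-almost every point. By scaling, the same holds for $\nu:=Z_{0,t}(\d x,1)$. By time reversal, $u_t$ has the law of $\nu':=Z_{0,t}(\d x,u_0)$. The measure $\nu'$ is the increasing limit of $Z_{0,t}(\d x,u_0\wedge k)\leq k\nu$, so $\nu'\ll\nu$. By the differentiation theorem for Radon measures, $\nu'(\ball(x,\varrho))/\nu(\ball(x,\varrho))$ has a positive finite limit for $\nu'$-almost every $x$. This proves \eqref{e.dim}.

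For the bounds on $\dm$, take $u_0=g_1$ and $\nu=u_t$. Write
\[
N_p(\nu,r)=\int\nu(\d x)\int g_r(x-z)\,m(r,z)^{p-1}\,\d z .
\]
For $|z-x|\leq\sqrt r$, \eqref{e.harnack} gives $c^{-1}m(r/2,x)\leq m(r,z)\leq c\,m(2r,x)$. Hence \eqref{e.dim}, \eqref{e.equiv} and Fatou's lemma show that, for all $p,\eta>0$,
\begin{align}\label{e.Nlow}
r^{(p-1)(d-\dm)/2-\eta}\,N_p(u_t,r)\longrightarrow\infty\quad\text{as $r\to0$, a.s.\ on }\{u_t\neq0\}.
\end{align}
The event $\{u_t\neq0\}$ has positive probability.

Let $p<1$. By Theorem~\ref{t.value}, $2p\kappa^2<d^2$. Let $\theta\in(0,d/2)$ be the smaller root of $4\theta(d-\theta)=2p\kappa^2$, and choose $w^2=\theta/(d-\theta)$ in \eqref{e.small}. Then $\sqrt{2p}\,\kappa w-dw^2=\theta(1-w^2)$, so $\E N_p(u_1,r)\leq c\,r^{(1-p)\theta/2}$. Comparing with \eqref{e.Nlow} by Fatou's lemma gives $d-\dm\geq\theta$. Sending $p\uparrow1$ proves the upper bound on $\dm$.

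Now let $p\in(1,2]$ and put $\delta:=d-2(b-1)/(p-1)$. The conditions $1<b<D$ and $\mu>0$ of Proposition~\ref{p.large} become
\[
\frac{2}{p-1}<\delta<d,\qquad \frac{p\kappa^2}{2}<(d-\delta)\Big(\delta-\frac2{p-1}\Big).
\]
They hold for all $\delta$ slightly below the right side of \eqref{e.dimlow}. For such $\delta$, we have $\Psi(u_t)<\infty$ a.s.\ for some $t>0$. By \eqref{e.Nlow}, this forces $(p-1)(d-\dm)/2\leq b-1$, that is, $\dm\geq\delta$. This proves \eqref{e.dimlow}. The large-$d$ limit follows by taking $p=1+d^{-1/2}$.
\end{proof}

\appendix
\section{Solutions and mollifiers}\label{s.a.sol}

\begin{lem}\label{l.sol}
If $\kappa$ is regular, the conclusions of Theorem~\ref{t.main}(1) hold with $u_t=Z_{0,t}(u_0,\cdot)$. If $\kappa$ is degenerate, the conclusions of Theorem~\ref{t.main}(2) hold.
\end{lem}
\begin{proof}
\emph{Existence.} Let $\kappa$ be regular. Define $u_t$ as the vague limit of $u^{1/n}_t$ when this limit exists, and as zero otherwise. This process is progressively measurable, and $u^\e_t(\varphi)\to u_t(\varphi)$ in $L^1$ for bounded $\varphi$.

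In the equation \eqref{e.weak} for $u^\e$, the left side and the time integral converge in $L^1$. So do the stochastic integrals. By Doob's inequality, they converge in probability uniformly on bounded time intervals. Their integrands
\[
1_{a\leq\e^{-2}}\,\big(k_a*(\psi_su^\e_s)\big)(y)
\]
are therefore Cauchy in probability in $L^2([0,t]\times(0,\infty)\times\R^d)$. For each $(s,a,y)$ they converge in $L^1(\P)$ to $(k_a*(\psi_su_s))(y)$, which identifies the limit. This proves \eqref{e.weak}. The choice $\psi=1$ gives the integrability condition of Definition~\ref{d.sol}.

\emph{Uniqueness and nonexistence.} Let $u$ be a solution for any $\kappa$. Fix $t$, $\e$, $\varphi\in C_{\mathrm b}^\infty$ and a real $\chi\in C^\infty_{\mathrm c}((0,t)\times(0,\e^{-2})\times\R^d)$. Put
\[
\mathcal V(s,x):=\int k_a(x-y)\chi(s,a,y)\,\d a\,\d y,\qquad
\mathcal E_s:=\exp\big(\mathrm i\,\xi(\chi1_{[0,s]})+\tfrac12\|\chi1_{[0,s]}\|_2^2\big).
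\]
Let $\psi\in C^{1,2}_{\mathrm b}$ solve $\partial_s\psi+\frac12\Delta\psi+\mathrm i\kappa\mathcal V\psi=0$ with $\psi_t=\varphi$. Use the continuous versions of $u_s(\psi_s)$ and $u_s(1)$ provided by \eqref{e.weak}. By It\^o's formula, $\mathcal E_su_s(\psi_s)$ is a local martingale. Its modulus is bounded by a constant multiple of $u_s(1)$. The latter is a nonnegative local martingale with constant mean, hence a martingale. Therefore
\[
\E[\mathcal E_tu_t(\varphi)]=u_0(\psi_0).
\]
The same computation applies to $u^\e$ and gives the same value. Since $\chi$ is arbitrary, $\E[u_t(\varphi)|\G_\e]=u^\e_t(\varphi)$. Thus $u^\e_t(\varphi)\to u_t(\varphi)$ in $L^1$. This proves uniqueness. Taking $\varphi=1$ shows that $\kappa$ is regular.

\emph{Mollifiers.} Convolution in $y$ with $\e^{-d}\rho(\cdot/\e)$ is a contraction of $L^2(\d s\,\d a\,\d y)$, and it tends strongly to the identity. Its second quantization $\Gamma_\e$ is a contraction of $L^1(\P)$ that applies this convolution to the kernel of each Wick exponential \cite[Chapter~4]{Jan}. Wick exponentials span a dense subspace, so $\Gamma_\e$ tends strongly to the identity on $L^1(\P)$. By the Feynman--Kac formula, for all $\e'>0$,
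\[
\E\big[u^{[\e]}_t(\varphi)\,\big|\,\G_{\e'}\big]=\Gamma_\e\,u^{\e'}_t(\varphi).
\]
If $\kappa$ is regular, sending $\e'\to0$ gives $u^{[\e]}_t(\varphi)=\Gamma_\e u_t(\varphi)$, which tends to $u_t(\varphi)$ in $L^1$. If $\kappa$ is degenerate, Jensen's inequality gives
\[
\limsup_{\e\to0}\E\,u^{[\e]}_t(1)^{1/2}\leq\E\,u^{\e'}_t(1)^{1/2},
\]
and the right side tends to zero as $\e'\to0$.
\end{proof}

\section{Proof of Corollary~\ref{c.polymer}}\label{s.a.polymer}
We have $\mathsf Z_t=Z^1_{0,t}(1_K,1)$. Let $\kappa>\kc$, and choose $\e\leq1$ with $\Xi(\kappa,\e)<1$. By \eqref{e.scaling}, $\mathsf Z_t$ has the law of $Z^\e_{0,\e^2t}(\e^{-d}1_{\e K},1)$. So $\E\mathsf Z_t^{1/2}$ decays exponentially by \eqref{e.fv}, and Jensen's inequality gives the claim.

Let $\kappa\leq\kc$. We always have $\E\log\mathsf Z_t\leq0$. Suppose that $\E\log\mathsf Z_t\leq-\eta t$ along a sequence $t\to\infty$, for some $\eta>0$. As a function of the white noise, $\log\mathsf Z_t$ is Lipschitz with constant $\kappa\sqrt t$. Gaussian concentration gives
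\[
\E\mathsf Z_t^q\leq\exp\big(-q\eta t+\tfrac12q^2\kappa^2t\big),
\]
which decays exponentially for small $q\in(0,1)$. The covering argument of \eqref{e.cover}, with the power $q$ in place of $1/2$, shows that $Z^\e_{0,1}(1_K,1)\to0$ in probability along $\e=t^{-1/2}$. This contradicts the regularity of $\kappa$. \qed

\end{document}
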